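\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\curl}{\operatorname{curl}}
\numberwithin{equation}{section}

\begin{document}
\title{Wall structure and global minimality of the vortices of the planar Ginzburg-Landau system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equivariant vortices of the magnetic Ginzburg-Landau (abelian Higgs) energy in the plane. Bolognesi conjectured that, as the degree tends to infinity, they become discs of normal phase bounded by a thin wall. We prove this for every value of the coupling constant by a perturbation argument, which also yields an expansion of the energy to all orders. In the whole type I regime, we show moreover that the vortex of any given degree is the only minimizer of the energy in its topological class, up to translations and gauge transformations. This confirms the description of the ground states predicted by Jaffe and Taubes.
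\end{abstract}

\noindent{\bf AMSC}: 35Q56, 34E15, 35B06, 82D55

\section{Introduction}
\subsection{The problem}
We consider the energy
\begin{equation}\label{eqE}
E(\psi,A)=\int_{\R^2}\left\{|D_A\psi|^2+B^2+W(|\psi|)\right\}dx,\qquad W(z)=\frac{\lambda}{4}(1-z^2)^2,
\end{equation}
where $\psi:\R^2\to\mathbb C$, $A:\R^2\to\R^2$, $D_A=(D_1,D_2)=\nabla-iA$, $B=\curl A$ and $\lambda>0$. It describes a superconductor with order parameter $\psi$ and magnetic field $B$. The material is of type I if $\lambda<1$ and of type II if $\lambda>1$. The energy is invariant under translations and under the gauge transformations $(\psi,A)\mapsto(e^{i\omega}\psi,A+\nabla\omega)$, $\omega\in H^2_{loc}$.

For an integer $n\geq1$, let $\mathcal C_n$ be the set of pairs $(\psi,A)\in H^1_{loc}\times H^1_{loc}$ with finite energy and degree $n$, that is
\begin{equation}\label{eqDeg}
\int_{\R^2}\left\{2J+(1-|\psi|^2)B\right\}dx=2\pi n,\qquad J=\operatorname{Im}\left(\overline{D_1\psi}\,D_2\psi\right).
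\end{equation}
If $|\psi|\to1$ at infinity, then $n$ is the winding number of $\psi$ on large circles. Negative degrees reduce to positive ones by complex conjugation.

The basic critical points in $\mathcal C_n$ have the form
\begin{equation}\label{eqAnsatz}
\psi=f(r)e^{in\theta},\qquad A=\left(n-rb(r)\right)\nabla\theta
\end{equation}
in polar coordinates. For such pairs $B=-(rb)'/r$, the energy density is $f'^2+f^2b^2+B^2+W(f)$, and the integrand in (\ref{eqDeg}) is $-\left(rb(1-f^2)\right)'/r$. The Euler-Lagrange equations become
\begin{equation}\label{eqSys}
\left\{\begin{array}{l}
N_1(f,b):=-f''-\frac1rf'+b^2f-\frac{\lambda}{2}(1-f^2)f=0,\\[4pt]
N_2(f,b):=-b''-\frac1rb'+\frac1{r^2}b+f^2b=0,
\end{array}\right.\qquad r>0.
\end{equation}
By a \emph{vortex} of degree $n$ we mean a solution of (\ref{eqSys}) such that
\begin{equation}\label{eqBC}
0<f<1,\quad b>0,\qquad (f,rb)\to(0,n)\ \text{as}\ r\to0,\qquad (f,rb)\to(1,0)\ \text{as}\ r\to\infty,
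\end{equation}
or the corresponding pair (\ref{eqAnsatz}).

\subsection{Known results}
Vortices exist for all $n$ and $\lambda$, see \cite{Plohr,BC}. Their uniqueness was shown in \cite{ABG} when $\lambda$ is large in terms of $n$, and we give a short proof for all $n$ and $\lambda$ in Lemma \ref{lemUnique}. We may therefore write $(f_n,b_n)$ for the vortex of degree $n$, $B_n$ for its magnetic field and $E_n$ for its energy.

For $\lambda=1$ the minimum of $E$ on $\mathcal C_n$ is $2\pi n$ \cite{Bog}, and there is a minimizer with any prescribed set of $n$ zeros \cite{Taubes}. The picture conjectured by Jaffe and Taubes \cite{JT} (see also \cite{Riv}) is that zeros repel each other if $\lambda>1$ and attract each other if $\lambda<1$. In the latter case the equivariant vortex should be the ground state in every degree. Gustafson and Sigal \cite{GS} proved the linearized version: the vortex is stable for all $n$ if $\lambda<1$, and it is unstable for $n\geq2$ if $\lambda>1$. Rivi\`ere \cite{Riv} treated the minimization problem for large $\lambda$. To our knowledge, global minimality for $\lambda<1$ has remained open.

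\subsection{The problem with large degree}
In (\ref{eqSys}) the components $f$ and $b$ compete, so one expects them to segregate when $n$ is large. Suppose that $f=0$ and $B=2n/R^2$ in a disc of radius $R$, while $f=1$ and $B=0$ outside. The bulk energy of this configuration is
\[
\pi R^2\left(\frac{4n^2}{R^4}+H_c^2\right),\qquad\text{where}\quad H_c:=\frac{\sqrt\lambda}{2}.
\]
It is least for $R=2\lambda^{-1/4}\sqrt n$, and its least value is $2\pi\sqrt\lambda\,n$. Bolognesi \cite{Bol} conjectured that this ``bag'', bounded by a wall of finite thickness, describes the vortex as $n\to\infty$. The conjecture was tested numerically in \cite{BG}, and formal expansions can be found in \cite{PW}.

Across the boundary of the bag, the pair $(f,b)$ should be governed by the one-dimensional problem
\begin{equation}\label{eqWall}
\left\{\begin{array}{l}
U''=UV^2-\frac\lambda2(1-U^2)U,\qquad V''=VU^2,\qquad t\in\R,\\[4pt]
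U(-\infty)=0,\quad U(+\infty)=1,\quad V(+\infty)=0,\quad V(t)+H_ct\to0\ \text{as}\ t\to-\infty.
\end{array}\right.
\end{equation}
This problem was solved in \cite{CHMO} (see Proposition \ref{proWall}) and was used in \cite{Chapman} to derive free boundary models formally. The surface tension of the wall is
\begin{equation}\label{eqTau}
\tau=\int_\R\left\{U'^2+U^2V^2+V'^2+W(U)+2H_cV'\right\}dt.
\end{equation}
The closest rigorous result that we know of is that of Cosenza, Goldman and Zilio \cite{CGZ}, who obtained a multiple of the perimeter as a $\Gamma$-limit of two-dimensional type I energies.

\subsection{Main results}
Our first result proves Bolognesi's conjecture for the energy (\ref{eqE}) in a sharp form.

\begin{thm}\label{thmWall}
Let $\lambda>0$ and $R_n=2\lambda^{-1/4}\sqrt n-\tau/\lambda$. As $n\to\infty$, it holds
\begin{equation}\label{eqThm1}
\sup_{r>0}\Big\{|f_n(r)-U(r-R_n)|+|B_n(r)+V'(r-R_n)|\Big\}=O(n^{-1/2}),
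\end{equation}
\begin{equation}\label{eqThm2}
B_n(0)=\frac{\sqrt\lambda}{2}+\frac{\tau}{2\lambda^{1/4}\sqrt n}+O(n^{-1}).
\end{equation}
Moreover, there are constants $e_j$, depending only on $\lambda$, such that for every $K\geq0$
\begin{equation}\label{eqThm3}
E_n=2\pi\sqrt\lambda\,n+4\pi\tau\lambda^{-1/4}\sqrt n+\sum_{j=0}^Ke_jn^{-j/2}+O\big(n^{-(K+1)/2}\big).
\end{equation}
\end{thm}

Our second result shows that these solutions are the ground states of a type I superconductor. The degree need not be large here.

\begin{thm}\label{thmMin}
Let $0<\lambda<1$ and $n\geq1$. Then $E(\psi,A)\geq E_n$ for every $(\psi,A)\in\mathcal C_n$. Equality holds if and only if $(\psi,A)$ is the vortex of degree $n$, up to a translation and a gauge transformation.
\end{thm}

By \cite{Taubes,GS}, the conclusion fails for all $n\geq2$ when $\lambda\geq1$. We do not classify the critical points that are not minimizers.

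\subsection{Method of proof}
The proof of Theorem \ref{thmWall} follows the scheme devised by Casteras and Sourdis \cite{CS} for segregated radial states of two-component Bose-Einstein condensates, which builds on \cite{BLWZ,AS}. Their inner problem consists of the differential equations in (\ref{eqWall}) with $\lambda=0$. As in their setting, the inner profile is unbounded, and its corrections do not decay but leave an affine tail. We take from \cite{CS} the idea of absorbing this tail into free parameters of an exact outer solution. Here these parameters are the radius of the bag and the field inside it. We also borrow their treatment of the linearized operator, where a blow-up argument produces the translation mode of the wall and a test against an approximate dilation mode rules it out.

Theorem \ref{thmMin} needs a different tool. We bound the magnetic part of the energy from below by duality, using a trial field which is a function of $|\psi|$. This is a variant of Bogomolny's argument \cite{Bog} and of the familiar use of the London equation \cite{SS}. If the slope of the trial field is suitably restricted, the resulting bound decreases under symmetric rearrangement. The restriction leads to a relaxed radial energy, which is smaller than the true one where $f'<fb$. The main point is that, for $\lambda<1$, minimizers of the relaxed energy satisfy $f'>fb$, so that nothing has been lost. For the vortex itself this inequality appears in \cite{GS}.

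\subsection{Outline of the paper}
Sections \ref{secApprox} and \ref{secGlue} contain the construction of the approximate solution, and Section \ref{secLinear} the linear estimates. Theorem \ref{thmWall} is proved in Section \ref{secPerturb} and Theorem \ref{thmMin} in Section \ref{secSym}. The two results are combined in Section \ref{secAppl}.

\subsection{Notation}
We write $N=(N_1,N_2)$ and $\jt=(1+t^2)^{1/2}$. A function is rapidly decreasing at $+\infty$ or $-\infty$ if it is $O(|t|^{-k})$ there for every $k$, together with all its derivatives. The Schwartz class on $\R$ is denoted by $\mathcal S$. We fix $\chi\in C^\infty(\R)$ with $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[0,\infty)$. In Sections \ref{secApprox}--\ref{secPerturb}, $R$ is a large radius,
\[
\eps=1/R,\qquad t=r-R,
\]
and $M\geq9$ is a fixed integer. The positive constants $C,c$ may depend on $\lambda$ and $M$, but not on $n$ or $R$.

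\section{Construction of the approximate solution $(f_{ap},b_{ap})$}\label{secApprox}

\subsection{The outer approximate solution $(f_{out},b_{out})$}
Given $R,H>0$, we set
\[
(f_{out},b_{out})=\left\{\begin{array}{ll}(0,H\beta),&r<R,\\ (1,0),&r>R,\end{array}\right.\qquad
\beta=\frac{R^2-r^2}{2r}=-t\,\frac{2+\eps t}{2(1+\eps t)}=-t+\frac\eps2t^2+\cdots.
\]
This pair solves (\ref{eqSys}) for $r\neq R$, and its magnetic field equals $H$ for $r<R$. It satisfies the condition at the origin in (\ref{eqBC}) exactly when
\begin{equation}\label{eqFlux}
HR^2=2n.
\end{equation}
For later use, we note that $|t|\leq\beta\leq R^2/(2r)$ for $r<R$, and that $\beta\leq\frac32|t|$ for $R/2\leq r<R$.

\subsection{The inner approximate solution $(f_{in},b_{in})$}
The inner construction rests on two propositions. In both we use the following decay principle. Let $u$ be bounded and $-u''+pu=h$ on a half-line, with $p\geq c>0$ and $h=O(|t|^{-k})$ for all $k$. Then $u=O(|t|^{-k})$ for all $k$, by comparison with $C|t|^{-k}+\delta e^{\sqrt c|t|/2}$ and letting $\delta\to0$. In each application, the same decay of the derivatives follows from the equations by interpolation and differentiation.

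\begin{prop}\label{proWall}
Problem (\ref{eqWall}) has a solution with $0<U<1$, $V>0$ and $U'>0>V'$. The functions $U$ and $V+H_ct$ are rapidly decreasing at $-\infty$, while $1-U$ and $V$ are rapidly decreasing at $+\infty$. Moreover,
\begin{equation}\label{eqHam}
U'^2+V'^2=U^2V^2+W(U).
\end{equation}
\end{prop}
\begin{proof}
It is proved in \cite{CHMO} that, for every $\lambda>0$, the differential equations have a positive monotone solution, unique up to translation, with the stated limits for $U$, and with $V(+\infty)=0$, $V'(-\infty)=-H_c$. (Their Ginzburg-Landau parameter is $\kappa=\sqrt{\lambda/2}$ and their potential is $V/\kappa$.) Since $V''>0$, we have $V'<0$. The strong maximum principle for the equation of $U'$ then gives $U'>0$. The decay principle applies to $U$ at $-\infty$, and to $V$ and $1-U$ at $+\infty$. Hence $V''$ is rapidly decreasing, so $V+H_ct$ has a limit at $-\infty$, which we make zero by a translation. Finally, the difference of the two sides of (\ref{eqHam}) is constant and vanishes at $+\infty$.
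\end{proof}

The linearization of (\ref{eqWall}) about $(U,V)$ is
\[
L(F,G)=\big(-F''+P_0F+2UVG,\ -G''+U^2G+2UVF\big),\qquad P_0=V^2-\frac\lambda2+\frac{3\lambda}2U^2.
\]
Let $Y$ be the Hilbert space of pairs in $H^1_{loc}(\R)$ with finite norm
\[
\|(F,G)\|_Y^2=\int_\R\left\{F'^2+(1+V^2)F^2+G'^2+1_{\{t>0\}}G^2\right\}dt.
\]
Its elements satisfy $|F|+\jt^{-1/2}|G|\leq C\|(F,G)\|_Y$ and $G=o(|t|^{1/2})$ at $-\infty$. In particular, compactly supported pairs are dense in $Y$.

\begin{prop}\label{proL}
The kernel of $L$ in $Y$ is spanned by $(U',V')$. For every $\mathbf h\in\mathcal S^2$ there exist $a\in\R$ and $F,G\in\mathcal S$ such that
\[
L(F,\,G-at\chi)=\mathbf h.
\]
\end{prop}
\begin{proof}
Clearly $(U',V')\in Y$ and $L(U',V')=0$. For a compactly supported pair $Z=(\alpha U',\gamma V')$, integration by parts gives
\[
\langle LZ,Z\rangle=\int_\R\left\{U'^2\alpha'^2+V'^2\gamma'^2+2UV|U'V'|(\alpha-\gamma)^2\right\}dt.
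\]
By density and Fatou's lemma, the right-hand side vanishes when $Z\in Y$ and $LZ=0$. Then $\alpha=\gamma$ is constant, which proves the first assertion.

We have $P_0\geq c(1+V^2)$ for large $|t|$, while $UV$ and $U^2-1_{\{t>0\}}$ decay faster than any power. So the symmetric operator $L:Y\to Y^*$ is a compact perturbation of a coercive one, and its range is the annihilator of $(U',V')$. Now $L(0,-t\chi)\in\mathcal S^2$, and integration by parts gives
\[
\int_\R L(0,-t\chi)\cdot(U',V')\,dt=-V'(-\infty)=H_c\neq0.
\]
We can thus choose $a$ such that $L(F,G)=\mathbf h-aL(0,-t\chi)$ has a solution in $Y$. By the decay principle, $F$ is rapidly decreasing at both ends and $G$ is rapidly decreasing at $+\infty$. At $-\infty$, the function $G''$ is rapidly decreasing and $G'\in L^2$, so $G$ converges rapidly to a constant. Since $V'(-\infty)\neq0$, we can make this constant zero by adding a multiple of $(U',V')$.
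\end{proof}

Let $G_0=V+H_ct\chi\in\mathcal S$. We look for the inner approximate solution, and for the field in the bag, in the form
\begin{equation}\label{eqInner}
f_{in}=U+\sum_{j=1}^M\eps^jF_j,\qquad b_{in}=\chi H\beta+\sum_{j=0}^M\eps^jG_j,\qquad H=H(\eps)=H_c+\sum_{j=1}^M\eps^jH_j,
\end{equation}
with $F_j,G_j\in\mathcal S$ and $H_j\in\R$. For any such choice, the difference between the inner and outer solutions decreases rapidly in $t$.

\subsection{Matching: Determination of the free parameters}
\begin{prop}\label{proInner}
One can choose $F_j,G_j,H_j$ in (\ref{eqInner}) so that, for every $k$,
\[
|N(f_{in},b_{in})|+|\partial_tN(f_{in},b_{in})|\leq C_k\eps^{M+1}\jt^{-k}\qquad\text{for }|t|\leq R/2.
\]
Moreover, $H_1=\tau/(2H_c)$.
\end{prop}
\begin{proof}
Writing $1/r=\eps/(1+\eps t)$, we regard $N(f_{in},b_{in})$ as a function of $(t,\eps)$ on the set $0\leq\eps\leq\frac12$, $|\eps t|\leq\frac12$. For any choice of the coefficients, all its partial derivatives are $O(\jt^{-k})$ for every $k$. Indeed, for $t\geq0$ each term contains $1-f_{in}$, $b_{in}$ or one of their derivatives. For $t\leq-1$ the linear part of $N_2$ annihilates $\beta$, and each remaining term contains $f_{in}$, some $G_j$, or one of their derivatives. The other factors, and their derivatives, grow at most polynomially in $t$.

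By Taylor's formula in $\eps$, it suffices to make the coefficients of $\eps^0,\dots,\eps^M$ vanish. The first one vanishes by (\ref{eqWall}). The coefficient of $\eps^j$ has the form
\[
L(F_j,\,G_j-H_jt\chi)-\mathbf h_j,
\]
where $\mathbf h_j$ depends only on the unknowns of index less than $j$. Taking $F_j=G_j=0$ and $H_j=0$ in the previous paragraph shows that $\mathbf h_j\in\mathcal S^2$. So Proposition \ref{proL} provides $F_j,G_j,H_j$ inductively.

For $j=1$ the equation reads $L(F_1,V_1)=(U',V')$, where $V_1=G_1+\chi\,(H_ct^2/2-H_1t)$. We multiply it by $(U',V')$ and integrate over $(-T,\infty)$. As $T\to\infty$, this gives
\[
\int_{-T}^\infty(U'^2+V'^2)\,dt=V_1'(-T)V'(-T)+o(1)=H_cH_1+H_c^2T+o(1).
\]
On the other hand, $\int_{-T}^\infty H_cV'\,dt=-H_c^2T+o(1)$. Adding the two relations and using (\ref{eqHam}) and (\ref{eqTau}), we get $H_cH_1=\int_\R(U'^2+V'^2+H_cV')\,dt=\tau/2$.
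\end{proof}

The remaining parameter $R$ is determined by (\ref{eqFlux}), which reads $\eps H(\eps)^{-1/2}=(2n)^{-1/2}$. For large $n$ this equation has a unique small solution $\eps$, which is an analytic function of $n^{-1/2}$. From the value of $H_1$ we find that
\begin{equation}\label{eqR}
R=\sqrt{2n/H_c}-\frac{H_1}{2H_c}+O(n^{-1/2})=R_n+O(n^{-1/2}).
\end{equation}

\section{Gluing: The global approximate solution}\label{secGlue}
Let $\zeta=\zeta_0(t/R)$, where $\zeta_0$ is smooth, equals $1$ on $[-\frac14,\frac14]$ and vanishes outside $(-\frac12,\frac12)$. We define
\[
(f_{ap},b_{ap})=\zeta\,(f_{in},b_{in})+(1-\zeta)(f_{out},b_{out}),\qquad B_{ap}=-(rb_{ap})'/r.
\]

\begin{prop}\label{proGlobal}
For large $n$, the following properties hold.
\begin{itemize}
\item[(i)] The remainder $\mathcal R=N(f_{ap},b_{ap})$ vanishes for $|t|\geq R/2$, and $|\mathcal R|+|\mathcal R'|\leq C\eps^{M+1}\jt^{-2}$.
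\item[(ii)] The functions $f_{ap}-f_{out}$, $b_{ap}-b_{out}$ and $B_{ap}-H1_{\{t<0\}}$ vanish for $|t|\geq R/2$. For $t\neq0$, they and their derivatives are $O(\jt^{-k})$ for every $k$, uniformly in $n$.
\item[(iii)] We have $|f_{ap}-U(t)|+|B_{ap}+V'(t)|\leq C\eps$ for all $r>0$, and $b_{ap}\to V$ locally uniformly in $t$ as $n\to\infty$.
\end{itemize}
\end{prop}
\begin{proof}
Assertions (ii) and (iii) follow directly from (\ref{eqInner}) and Proposition \ref{proWall}, since $-(r\beta)'/r=1$. For $|t|\leq R/4$, assertion (i) is Proposition \ref{proInner}. For $|t|\geq R/4$ the outer pair is an exact solution. By (ii), it differs there from $(f_{ap},b_{ap})$ by $O(R^{-k})$ for every $k$, with all derivatives, and the two coincide for $|t|\geq R/2$.
\end{proof}

\section{Linear analysis}\label{secLinear}
Let $X$ be the completion of $C_c^\infty(0,\infty)^2$ in the norm
\[
\|Z\|_X^2=\int_0^\infty\left\{|Z'|^2+(1+r^{-2})|Z|^2\right\}r\,dr.
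\]
Its elements tend to zero at $0$ and at $\infty$, and $\|Z\|_{L^\infty}\leq\|Z\|_X$. With the pairing $\langle\cdot,\cdot\rangle$ of $L^2(r\,dr)$, the linearization of $N$ about $(f_{ap},b_{ap})$ is the bounded symmetric operator $\mathcal L:X\to X^*$ given by
\[
\mathcal L\left(\begin{array}{c}\varphi\\ \eta\end{array}\right)=\left(\begin{array}{c}
-\varphi''-\frac1r\varphi'+P\varphi+2f_{ap}b_{ap}\eta\\[3pt]
-\eta''-\frac1r\eta'+\left(\frac1{r^2}+f_{ap}^2\right)\eta+2f_{ap}b_{ap}\varphi\end{array}\right),\qquad P=b_{ap}^2-\frac\lambda2+\frac{3\lambda}2f_{ap}^2.
\]

\begin{prop}\label{proLinear}
For large $n$, the operator $\mathcal L$ is invertible and $\|\mathcal L^{-1}\|_{X^*\to X}\leq CR^3$.
\end{prop}
\begin{proof}
We use the norms
\[
\|(\varphi,\eta)\|_R^2=\eps\int_0^\infty\left\{\varphi'^2+(1+b_{ap}^2)\varphi^2+\eta'^2+\left(r^{-2}+1_{\{t>0\}}\right)\eta^2\right\}r\,dr,\qquad
\|\mathbf h\|_*=\sup_{\|Z\|_R=1}\eps\langle\mathbf h,Z\rangle.
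\]
Since $|b_{ap}|\leq CR^2(1+1/r)$ everywhere and $b_{ap}\geq cR^2/r$ for $r\leq R/2$, it holds
\[
cR^{-3/2}\|Z\|_X\leq\|Z\|_R\leq CR^{3/2}\|Z\|_X,\qquad\|\mathbf h\|_*\leq CR^{1/2}\|\mathbf h\|_{X^*}.
\]
A symmetric operator that is bounded from below in norm is invertible. It is therefore enough to prove that
\[
\|Z\|_R\leq CR\,\|\mathcal LZ\|_*.
\]

If this fails, then along a sequence $n\to\infty$ there are $Z=Z_n\in X$ with
\begin{equation}\label{eqContra}
\|Z\|_R=1,\qquad\|\mathcal LZ\|_*=o(\eps).
\end{equation}
The first relation implies that
\begin{equation}\label{eqPoint}
|Z|\leq C\jt^{1/2}\qquad\text{for }|t|\leq R/2.
\end{equation}
As functions of $t$, a subsequence of the $Z_n$ converges locally uniformly and weakly in $H^1_{loc}(\R)$. The limit belongs to $Y$ and is annihilated by $L$. By Proposition \ref{proL}, it equals $\mu(U',V')$ for some $\mu\in\R$.

To show that $\mu=0$, we use the dilation mode
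\[
D=\frac{d}{ds}\Big|_{s=1}\big(f_{ap}(sr),\,sb_{ap}(sr)\big)=\big(rf_{ap}',\,-rB_{ap}\big).
\]
It equals $(0,-Hr)$ for $r\leq R/2$ and vanishes for $r\geq3R/2$. Hence $D\in X$, and Proposition \ref{proGlobal}(ii) gives $\|D\|_R\leq CR$. For any pair $(f,b)$, the dilated pair $(f(sr),sb(sr))$ is mapped by $N$ to
\[
\Big(s^2N_1(f,b)+(s^2-1)\tfrac\lambda2(1-f^2)f,\ \ s^3N_2(f,b)+(s-s^3)f^2b\Big)(sr).
\]
Differentiating at $s=1$, we obtain
\[
\mathcal LD=\big(\lambda(1-f_{ap}^2)f_{ap},\,-2f_{ap}^2b_{ap}\big)+\big(r\mathcal R_1'+2\mathcal R_1,\,r\mathcal R_2'+3\mathcal R_2\big).
\]
Both terms vanish for $|t|\geq R/2$. The first is $O(\jt^{-2})$ and the second is $O(\eps^M\jt^{-2})$. So (\ref{eqPoint}) and dominated convergence give
\[
\eps\langle\mathcal LD,Z\rangle\to\mu\int_\R\left\{\lambda(1-U^2)UU'-2U^2VV'\right\}dt.
\]
The last integral is positive. On the other hand, $|\eps\langle\mathcal LD,Z\rangle|\leq\|\mathcal LZ\|_*\|D\|_R\to0$ by (\ref{eqContra}). Thus $\mu=0$, that is, $Z\to0$ locally uniformly in $t$.

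By Proposition \ref{proGlobal}, there is a $T>0$ independent of $n$ such that $P\geq c(1+b_{ap}^2)$ for $|t|\geq T$ and $f_{ap}^2\geq c$ for $t\geq T$. Also, $f_{ap}b_{ap}$ vanishes for $|t|\geq R/2$ and is $O(\jt^{-3})$. Consequently,
\[
o(1)=\eps\langle\mathcal LZ,Z\rangle\geq c\|Z\|_R^2-C\int_{|t|\leq R/2}\jt^{-3}|Z|^2dt.
\]
The last integral tends to zero by (\ref{eqPoint}) and dominated convergence, contradicting (\ref{eqContra}).
\end{proof}

\section{The perturbation argument: Existence and uniqueness of the vortex}\label{secPerturb}
We write $(f,b)=(f_{ap},b_{ap})+Z$ with $Z=(\varphi,\eta)\in X$. Then (\ref{eqSys}) becomes
\begin{equation}\label{eqFixed}
Z=-\mathcal L^{-1}\big(\mathcal R+\mathcal N(Z)\big),\qquad
\mathcal N(Z)=\left(\begin{array}{c}
f_{ap}\eta^2+2b_{ap}\varphi\eta+\varphi\eta^2+\frac\lambda2(3f_{ap}\varphi^2+\varphi^3)\\[3pt]
b_{ap}\varphi^2+2f_{ap}\varphi\eta+\varphi^2\eta\end{array}\right).
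\end{equation}

\begin{prop}\label{proPerturb}
For large $n$, equation (\ref{eqFixed}) has a solution with $\|Z\|_X\leq\eps^{M-3}$. The corresponding pair $(f,b)$ is a vortex of degree $n$.
\end{prop}
\begin{proof}
Proposition \ref{proGlobal} gives $\|\mathcal R\|_{X^*}\leq C\eps^{M+1/2}$. Since $|b_{ap}|\leq CR^2(1+1/r)$ and $\|Z\|_{L^\infty}\leq\|Z\|_X$, on the unit ball of $X$ we have
\[
\|\mathcal N(Z)-\mathcal N(\tilde Z)\|_{X^*}\leq CR^2\big(\|Z\|_X+\|\tilde Z\|_X\big)\|Z-\tilde Z\|_X.
\]
By Proposition \ref{proLinear}, the right-hand side of (\ref{eqFixed}) has norm at most $C\eps^{M-5/2}$ at $Z=0$, and Lipschitz constant at most $C\eps^{M-8}$ on the ball of radius $\eps^{M-3}$. As $M\geq9$, it is a contraction of this ball into itself. Its fixed point gives a classical solution of (\ref{eqSys}).

It remains to verify (\ref{eqBC}). The function $y=rb$ satisfies
\begin{equation}\label{eqy}
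-y''+\frac1ry'+f^2y=0.
\end{equation}
Since $Z\in X$, we have $f(0)=0$, $f(\infty)=1$, $y(0)=n$, and $y=o(r)$ at infinity. Comparison with $C/r+\delta r$ for large $r$, with $\delta\to0$, shows that $y(\infty)=0$. The maximum principle then gives $y>0$. If $f\geq1$ somewhere, then $f$ attains its maximum, and at that point $N_1(f,b)\geq b^2f>0$, which is impossible. So $f<1$. Finally, fix $T$ so that $b^2>\lambda/2$ for $t\leq-T$ and all large $n$. For $t\geq-T$ we have $f\geq U(-T)-C\eps>0$. For $t\leq-T$, the inequality $f>0$ follows from the maximum principle applied to the first equation of (\ref{eqSys}).
\end{proof}

The next lemma combines sliding by dilations with the quotient argument of \cite{BO}.

\begin{lem}\label{lemUnique}
For every $\lambda>0$ and $n\geq1$, there is at most one vortex of degree $n$.
\end{lem}
\begin{proof}
Let $(f,b)$ be a vortex and $y=rb$. Near the origin, comparison with $r^{1/2}$ gives $f=O(r^{1/2})$. Hence $B'=-f^2y/r$ is bounded there, and $y=n+O(r^2)$. The equation for $f$ is then a bounded perturbation of $f''+f'/r=n^2f/r^2$, so that
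\begin{equation}\label{eqOrigin}
f\sim c_0r^n,\qquad f'\sim nc_0r^{n-1}\qquad\text{as }r\to0,\text{ for some }c_0>0.
\end{equation}

Let $(\tilde f,\tilde y/r)$ be a second vortex. For $s\geq1$, set $f_s(r)=f(sr)$ and $y_s(r)=y(sr)$. We claim that
\begin{equation}\label{eqClaim}
sf_s\geq\tilde f\ \text{ on }(0,\infty)\quad\Longrightarrow\quad f_s\geq\tilde f\ \text{ on }(0,\infty).
\end{equation}
Indeed, $z=\tilde y-y_s$ vanishes at $0$ and $\infty$, and $-z''+z'/r+\tilde f^2z=(s^2f_s^2-\tilde f^2)y_s\geq0$. So $\tilde y\geq y_s$. It follows that $w=rf_s^2(\tilde f/f_s)'$ satisfies
\[
w'=rf_s\tilde f\left\{\frac{\tilde y^2-y_s^2}{r^2}+\frac\lambda2\left(s^2(1-f_s^2)-(1-\tilde f^2)\right)\right\}\geq\frac\lambda2\,rf_s\tilde f\,(\tilde f^2-f_s^2),
\]
and $w(0)=0$ by (\ref{eqOrigin}). Suppose that $\{\tilde f>f_s\}$ has a component $(r_1,r_2)$. Then $w(r_1)\geq0$ and $w'>0$ on $(r_1,r_2)$, so $\tilde f/f_s$ is increasing and larger than $1$ there. This is impossible, because $\tilde f/f_s\to1$ as $r\to r_2\leq\infty$. The claim is proved.

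By (\ref{eqOrigin}) and (\ref{eqBC}), the hypothesis of (\ref{eqClaim}) holds for large $s$. Let $s_*\geq1$ be the least value for which it holds, so that $f_{s_*}\geq\tilde f$. By the same two relations, $f_s/f_{s_*}\to1$ uniformly as $s\to s_*$. If $s_*>1$, the hypothesis would therefore hold for some $s\in(1,s_*)$. Thus $s_*=1$ and $f\geq\tilde f$. Exchanging the two vortices gives $f=\tilde f$, and then $y=\tilde y$ by (\ref{eqy}).
\end{proof}

\subsection{Proof of Theorem \ref{thmWall}}
\begin{proof}
By Lemma \ref{lemUnique}, for every $M\geq9$ and large $n$ the solution of Proposition \ref{proPerturb} is $(f_n,b_n)$. In particular, $|f_n-f_{ap}|\leq\eps^{M-3}$. The difference $B_n-B_{ap}=-(r\eta)'/r$ is $O(\eps^{M-3})$ in $L^2(r\,dr)$, and
\[
(B_n-B_{ap})'=f_{ap}^2b_{ap}-f_n^2b_n-\mathcal R_2.
\]
The right-hand side is $O(\eps^{M-5})$ in $L^1(I)$, uniformly over the intervals $I\subset(0,\infty)$ of length one. Near the origin we use here that $f_{ap}=0$ and $\int_0^\infty\varphi^2r^{-1}dr\leq\|Z\|_X^2$. Hence $|B_n-B_{ap}|\leq C\eps^{M-5}$ everywhere. Now (\ref{eqThm1}) follows from Proposition \ref{proGlobal}(iii) and (\ref{eqR}). Since $B_{ap}(0)=H_c+\eps H_1+O(\eps^2)$, we also obtain (\ref{eqThm2}).

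Let $E_{ap}$ be the energy of $(f_{ap},b_{ap})$. Expanding the energy, we find that
\begin{equation}\label{eqEdiff}
E_n-E_{ap}=4\pi\langle\mathcal R,Z\rangle+O\big(R^4\|Z\|_X^2\big)=O(\eps^{2M-10}).
\end{equation}
Let
\[
e=f_{ap}'^2+f_{ap}^2b_{ap}^2+B_{ap}^2+W(f_{ap})-2H_cB_{ap}-(H-H_c)^21_{\{t<0\}}.
\]
This function vanishes for $|t|\geq R/2$, because $W(0)=H_c^2$. Using $\int_0^\infty B_{ap}\,r\,dr=n$, we get
\[
E_{ap}=4\pi H_cn+\pi R^2(H-H_c)^2+2\pi R\int_{|t|\leq R/2}(1+\eps t)\,e\,dt.
\]
In the last integral we may replace $(f_{ap},b_{ap})$ by $(f_{in},b_{in})$, with an error $O(\eps^k)$ for every $k$. As in the proof of Proposition \ref{proInner}, all $\eps$-derivatives of the new integrand are $O(\jt^{-k})$. So the integral has an asymptotic expansion in powers of $\eps$, and its leading term is $\tau$ by (\ref{eqTau}). The second term above is a polynomial in $\eps$, and $\eps$ is analytic in $n^{-1/2}$. In view of (\ref{eqR}) and (\ref{eqEdiff}), we obtain (\ref{eqThm3}) for any given $K$ by taking $M$ large. The coefficients do not depend on $M$, since asymptotic expansions are unique.
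\end{proof}

\section{The rearrangement argument: Minimality of the vortex}\label{secSym}
Throughout this section, $0<\lambda<1$ and $n\geq1$.

\subsection{A decomposition of the energy}
We call a Borel function $q:[0,\infty)\to[0,1]$ \emph{admissible} if it vanishes on $[1,\infty)$. We associate with it the function
\[
\Phi(z)=\int_z^\infty s\,q(s)\,ds.
\]
Given $(\psi,A)$, let $j=\operatorname{Im}(\bar\psi D_A\psi)$. We set $p=j/|\psi|$ where $\psi\neq0$, and $p=0$ elsewhere. With $\nabla^\perp=(-\partial_2,\partial_1)$, almost everywhere it holds
\begin{equation}\label{eqPolar}
|D_A\psi|^2=\big|\nabla|\psi|\big|^2+|p|^2,\qquad J=p\cdot\nabla^\perp|\psi|.
\end{equation}

\begin{lem}\label{lemDecomp}
Let $(\psi,A)\in\mathcal C_n$ and let $q$ be admissible. With $q$, $\Phi$ and $W$ evaluated at $|\psi|$ under the integrals,
\begin{equation}\label{eqDecomp}
\begin{split}
E(\psi,A)=4\pi n\Phi(0)&+\int_{\R^2}\left\{(1-q^2)\big|\nabla|\psi|\big|^2+W-\Phi^2\right\}dx\\
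&+\int_{\R^2}\left\{\big|p-q\nabla^\perp|\psi|\big|^2+(B-\Phi)^2\right\}dx.
\end{split}
\end{equation}
\end{lem}
\begin{proof}
Expanding the squares and using (\ref{eqPolar}), we see that (\ref{eqDecomp}) is equivalent to
\begin{equation}\label{eqNull}
\int_{\R^2}\left\{q(|\psi|)J+\Phi(|\psi|)B\right\}dx=2\pi n\Phi(0).
\end{equation}
Suppose first that $q\in C_c^\infty(0,1)$. Let $\rho=|\psi|^2$ and $\Lambda(\rho)=\Phi(0)(1-\rho)-\Phi(\sqrt\rho)$. The function $\Lambda(\rho)/\rho$ is smooth and bounded on $[0,\infty)$. For smooth pairs we have $\curl j=2J-\rho B$ and $j\cdot\nabla^\perp\rho=2\rho J$, and therefore
\[
\curl\Big(\frac{\Lambda(\rho)}\rho\,j\Big)=2\Lambda'(\rho)J-\Lambda(\rho)B=q(|\psi|)J+\Phi(|\psi|)B-\Phi(0)\big\{2J+(1-\rho)B\big\}.
\]
By mollification, this identity holds in the sense of distributions for pairs in $H^1_{loc}$. Its right-hand side is integrable. The vector field on the left is bounded by $C|1-\rho||D_A\psi|$, so it is integrable too. Hence the right-hand side has integral zero, and (\ref{eqNull}) follows from (\ref{eqDeg}).

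A general $q$ is the limit almost everywhere of admissible functions in $C_c^\infty(0,1)$. By (\ref{eqPolar}), $J$ vanishes almost everywhere on the preimage under $|\psi|$ of any null set. Also, $0\leq\Phi(z)\leq\frac12|1-z^2|$ for every admissible function. So (\ref{eqNull}) passes to the limit by dominated convergence.
\end{proof}

\subsection{The relaxed radial problem}
Let $\mathcal F$ be the set of nondecreasing, locally absolutely continuous functions $f:(0,\infty)\to[0,1]$ with $\int_0^\infty(f'^2+W(f))\,r\,dr<\infty$. Each of them has a limit $f(0)$ at the origin and tends to $1$ at infinity. Let $\mathcal Y$ be the set of functions
\[
y(r)=n-\int_0^rB(s)\,s\,ds,\qquad B\in L^2(r\,dr).
\]
On $\mathcal F\times\mathcal Y$ we define
\[
\mathcal I(f,y)=nf(0)^2+\int_0^\infty\left\{g\Big(f',\frac{fy}r\Big)+B^2+W(f)\right\}r\,dr,\qquad I_n=\inf\mathcal I,
\]
where, for $\alpha\geq0$ and $\gamma\in\R$,
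\[
g(\alpha,\gamma)=2\alpha\gamma+(\alpha-\gamma)_+^2=\left\{\begin{array}{ll}\alpha^2+\gamma^2,&\gamma\leq\alpha,\\ 2\alpha\gamma,&\gamma\geq\alpha.\end{array}\right.
\]
The function $g$ is $C^1$ and convex in each variable separately. It satisfies $g\geq\alpha^2$ and $\partial_\gamma g=2\min\{\alpha,\gamma\}$. In particular, truncating $y$ to the range $[0,n]$ does not increase $\mathcal I$. If $0\leq y\leq n$, integrating $y(f^2)'$ by parts gives
\begin{equation}\label{eqBog}
\mathcal I(f,y)=n+\int_0^\infty\left\{\sigma^2+B^2-(1-f^2)B+W(f)\right\}r\,dr,\qquad\sigma:=\Big(f'-\frac{fy}r\Big)_+.
\end{equation}

\begin{lem}\label{lemDual}
For each $f\in\mathcal F$, the functional $\mathcal I(f,\cdot)$ has a unique minimizer $y\in\mathcal Y$. It satisfies
\begin{equation}\label{eqB}
0\leq y\leq n,\qquad B'=-f\min\{f',fy/r\},\qquad0\leq B\leq\tfrac12(1-f^2).
\end{equation}
Moreover, there is an admissible $q$ such that $B=\Phi(f)$, $q(f)f'=\min\{f',fy/r\}$ almost everywhere, and
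\begin{equation}\label{eqDual}
\mathcal I(f,y)=2n\Phi(0)+\int_0^\infty\left\{(1-q(f)^2)f'^2+W(f)-\Phi(f)^2\right\}r\,dr.
\end{equation}
\end{lem}
\begin{proof}
As a function of $B\in L^2(r\,dr)$, the functional is strictly convex and coercive. It is lower semicontinuous by Fatou's lemma, and it is finite at $B=0$ by (\ref{eqBog}). So it has a unique minimizer, and $0\leq y\leq n$ by truncation. Variations of $y$ in $C_c^\infty(0,\infty)$ give the equation for $B'$. Thus $B$ is nonincreasing, and $B(\infty)=0$ because $B\in L^2(r\,dr)$. For $r_1<r_2$, the equation gives
\[
0\leq B(r_1)-B(r_2)\leq\tfrac12\left(f(r_2)^2-f(r_1)^2\right).
\]
Letting $r_2\to\infty$ completes the proof of (\ref{eqB}).

The last inequality also shows that $B=\Phi(f)$ for a Lipschitz function $\Phi$ on $[f(0),1]$ with $\Phi(1)=0$ and $0\leq-\Phi'(z)\leq z$. We extend it by $\Phi(z)=B(0)+\frac12(f(0)^2-z^2)$ for $z\leq f(0)$ and by zero for $z\geq1$. Then $q(z)=-\Phi'(z)/z$ is admissible, after modification on a null set. The chain rule gives $B'=-q(f)ff'$, so $q(f)f'=\min\{f',fy/r\}$ almost everywhere. Consequently,
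\[
g(f',fy/r)=(1-q(f)^2)f'^2-2B'y/r.
\]
Now $-\int_0^\infty B'y\,dr=nB(0)-\int_0^\infty B^2r\,dr$ and $2B(0)+f(0)^2=2\Phi(0)$, which yields (\ref{eqDual}).
\end{proof}

We recall two facts about the symmetric decreasing rearrangement $v^*$ of a nonnegative function $v\in H^1(\R^2)$. The P\'olya-Szeg\H{o} inequality states that $\|\nabla v^*\|_{L^2}\leq\|\nabla v\|_{L^2}$. By the theorem of Brothers and Ziemer \cite{BZ}, if equality holds and $\nabla v^*\neq0$ almost everywhere on $\{0<v^*<\sup v\}$, then $v$ is a translate of $v^*$.

\begin{prop}\label{proSym}
Let $(\psi,A)\in\mathcal C_n$, $u=(1-|\psi|)_+$ and $f=1-u^*$. Then $f\in\mathcal F$. If $y$ is the corresponding minimizer in Lemma \ref{lemDual}, then
\[
E(\psi,A)\geq2\pi\,\mathcal I(f,y)\geq2\pi I_n.
\]
\end{prop}
\begin{proof}
Finite energy implies that $u\in H^1(\R^2)$, and so $f\in\mathcal F$. We apply (\ref{eqDecomp}) with the function $q$ that Lemma \ref{lemDual} associates with $f$. We discard the last integral, and also the contribution of $\{|\psi|\geq1\}$ to the first one, which is nonnegative. Setting
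\[
\Theta(s)=\int_0^s\sqrt{1-q(1-z)^2}\,dz,\qquad0\leq s\leq1,
\]
we arrive at
\begin{equation}\label{eqTheta}
E(\psi,A)\geq4\pi n\Phi(0)+\int_{\R^2}|\nabla\Theta(u)|^2dx+\int_{\R^2}(W-\Phi^2)(1-u)\,dx.
\end{equation}
Since $\Theta$ is Lipschitz and nondecreasing, $\Theta(u)^*=\Theta(u^*)$. Replacing $u$ by $u^*$ therefore does not increase the first integral in (\ref{eqTheta}), and it leaves the second unchanged. By (\ref{eqDual}), the result of this replacement is $2\pi\,\mathcal I(f,y)$.
\end{proof}

The hypothesis $\lambda<1$ enters through the following proposition.

\begin{prop}\label{proRelax}
The infimum $I_n$ is attained. If $(f,y)$ is any minimizer, then $(f,y/r)$ is the vortex of degree $n$, its energy is $2\pi I_n$, and $f'>fy/r$ on $(0,\infty)$.
\end{prop}
\begin{proof}
\emph{Step 1: Existence.} Take a minimizing sequence $(f_i,y_i)$ with $0\leq y_i\leq n$. Since $g\geq\alpha^2$, the sequences $f_i'$ and $B_i$ are bounded in $L^2(r\,dr)$. Along a subsequence they converge weakly, while $f_i\to f$ and $y_i\to y$ locally uniformly in $(0,\infty)$, with $(f,y)\in\mathcal F\times\mathcal Y$. The integral over $(\delta,1/\delta)$ in $\mathcal I$ is lower semicontinuous under this convergence, because $g$ is convex in $\alpha$. Near the origin we use $g\geq2\alpha\gamma$ and $y_i\geq n-C\delta$ on $(0,\delta)$, which give
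\[
nf_i(0)^2+\int_0^\delta g(f_i',f_iy_i/r)\,r\,dr\geq(n-C\delta)f_i(\delta)^2.
\]
Letting $i\to\infty$ and then $\delta\to0$, we conclude that $(f,y)$ is a minimizer.

We also have $I_n<n$. To see this, take $f=1-\delta\phi$ and $B=\frac12(1-f^2)$, where $\phi\not\equiv0$ is smooth, nonincreasing and compactly supported in $[0,\infty)$. For small $\delta>0$ we have $n/2\leq y\leq n$ and $\sigma=0$. Then (\ref{eqBog}) gives $\mathcal I=n-\frac{1-\lambda}4\int_0^\infty(1-f^2)^2r\,dr<n$. Since $\mathcal I(1,y)\geq n$, no minimizer has $f\equiv1$.

\smallskip
\emph{Step 2: The optimality conditions.} Let $(f,y)$ be any minimizer, so that (\ref{eqB}) holds. Let $r_0\geq0$ be such that $\{f>0\}=(r_0,\infty)$, and define
\[
k=B-\frac\lambda2(1-f^2),\qquad S(r)=\int_0^r\left(\sigma^2+f^2k\right)s\,ds.
\]
These functions are continuous, with $S(r_0)=0$ and $k(\infty)=0$. For $\xi\in L^2$ with compact support in $(r_0,\infty)$, consider
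\[
f_\delta(r)=f(r)\exp\Big(-\delta\int_r^\infty\xi\,ds\Big).
\]
It coincides with $f$ for large $r$, so it belongs to $\mathcal F$ whenever $f'+\delta\xi f\geq0$. By (\ref{eqBog}) and Fubini's theorem,
\[
\frac d{d\delta}\Big|_{\delta=0}\mathcal I(f_\delta,y)=2\int_0^\infty\xi\,(rf\sigma-S)\,dr.
\]
Taking $\xi\geq0$ and $\delta>0$, we find that $rf\sigma\geq S$ almost everywhere in $(r_0,\infty)$. Taking $\xi=\vartheta f'/f$ with $\vartheta$ bounded and compactly supported, and $\delta$ of either sign, we find that equality holds almost everywhere on $\{f'>0\}$. Since $\sigma>0$ implies $f'>0$, it follows that
\begin{equation}\label{eqOpt}
rf\sigma=S_+\ \text{ a.e. in }(r_0,\infty),\qquad f'=0\ \text{ a.e. on }\{S<0\}.
\end{equation}
By (\ref{eqB}) we have $B'=-ff'+f\sigma$. Hence, on $(r_0,\infty)$,
\begin{equation}\label{eqSk}
S'=\frac{S_+^2}{rf^2}+rf^2k,\qquad k'=\frac{S_+}r-(1-\lambda)ff'.
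\end{equation}
In particular, $S$ is $C^1$ there.

\smallskip
\emph{Step 3: $f<1$.} Otherwise $\{f=1\}=[r_1,\infty)$ for some $r_1>r_0$. On this half-line $\sigma=0$ and $B=0$, so $S(r_1)\leq0$ and $k(r_1)=0$. Integrating the second equation of (\ref{eqSk}), for $r_0<r<r_1$ we get
\begin{equation}\label{eqk}
k(r)=\frac{1-\lambda}2\left(1-f(r)^2\right)-\int_r^{r_1}\frac{S_+(s)}s\,ds.
\end{equation}
The first equation then gives, for $r$ close to $r_1$,
\[
S(r)\leq-\int_r^{r_1}f^2k\,s\,ds\leq C(r_1-r)^2\max_{[r,r_1]}S_+.
\]
Thus $S_+=0$ in a left neighbourhood of $r_1$. There $k>0$ by (\ref{eqk}), so $S'>0$ and $S<0$. By (\ref{eqOpt}), $f$ is constant in this neighbourhood, which contradicts the definition of $r_1$.

\smallskip
\emph{Step 4: $S>0$ on $(r_0,\infty)$.} Suppose that $S(\bar r)\leq0$ and $k(\bar r)\leq0$ for some $\bar r>r_0$. By (\ref{eqSk}), on compact subsets of $(r_0,\infty)$ we have $(S_++k_+)'\leq C(S_++k_+)$ almost everywhere. Gronwall's inequality gives $S\leq0$ on $[\bar r,\infty)$. Then (\ref{eqSk}) and Step 3 lead to the contradiction
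\[
0=k(\infty)=k(\bar r)-\frac{1-\lambda}2\left(1-f(\bar r)^2\right)<0.
\]
Therefore $k>0$, and hence $S'>0$, at every point of $(r_0,\infty)$ where $S\leq0$. If there were such a point, $S$ would be negative and increasing on the whole interval between $r_0$ and that point. This is incompatible with $S(r_0)=0$.

\smallskip
\emph{Step 5: Conclusion.} By (\ref{eqOpt}) and Step 4, on $(r_0,\infty)$ we have
\[
f'=\frac{fy}r+\frac S{rf}>\frac{fy}r.
\]
As $f=0$ on $(0,r_0)$, it follows that $g(f',fy/r)=f'^2+f^2y^2/r^2$ and $B'=-f^2y/r$ almost everywhere in $(0,\infty)$. Since $\mathcal I$ is finite and $y(0)=n$, we must have $f(0)=0$. Since $y$ is nonincreasing and $\int_0^\infty fy\,r^{-1}dr\leq\int_0^\infty f'dr=1$, we must have $y(\infty)=0$. So the pair (\ref{eqAnsatz}) with $b=y/r$ belongs to $\mathcal C_n$ and has energy $2\pi I_n$. By Proposition \ref{proSym}, it minimizes $E$ in $\mathcal C_n$. Variations of $f$ in $C_c^\infty(0,\infty)$ preserve the degree, so $N_1(f,b)=0$ on all of $(0,\infty)$. The relation $B'=-f^2b$ is the equation $N_2(f,b)=0$. Uniqueness for the Cauchy problem now gives $r_0=0$ and $y>0$. Hence (\ref{eqBC}) holds, and $(f,b)=(f_n,b_n)$ by Lemma \ref{lemUnique}.
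\end{proof}

\subsection{Proof of Theorem \ref{thmMin}}
\begin{proof}
Propositions \ref{proSym} and \ref{proRelax} give $E\geq2\pi I_n=E_n$ on $\mathcal C_n$, with equality for the vortex and hence for its translates and gauge transforms.

Conversely, suppose that $E(\psi,A)=E_n$. Then equality holds at every step of the proof of Proposition \ref{proSym}. In particular, the pair $(f,y)$ considered there minimizes $\mathcal I$, so it equals $(f_n,rb_n)$. By Lemma \ref{lemDual} and Proposition \ref{proRelax},
\[
f_n'>0,\qquad q(f_n)=f_nb_n/f_n'<1\quad\text{almost everywhere}.
\]
Thus $\Theta$ is strictly increasing, and $\nabla\Theta(u^*)\neq0$ almost everywhere. By the theorem of Brothers and Ziemer, after a translation we have $\Theta(u)=\Theta(u^*)$. As $f_n<1$, this means that $|\psi|=f_n(r)$.

The last integral in (\ref{eqDecomp}) also vanishes, and so
\[
B=\Phi(f_n)=B_n,\qquad j=f_n\,q(f_n)\nabla^\perp f_n=f_n^2\,rb_n\nabla\theta.
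\]
Hence $(\psi,A)$ has the same modulus, magnetic field and current as the vortex $(\psi_n,A_n)$. Since $\curl(A-A_n)=0$, a gauge transformation makes $A=A_n$. The quotient $w=\psi/\psi_n$ has modulus one on $\R^2\setminus\{0\}$, and the equality of the currents gives $\operatorname{Im}(\bar w\nabla w)=0$. So $w$ is constant, and the proof is complete.
\end{proof}

\section{Applications of the main results}\label{secAppl}
Taken together, the two theorems establish the bag picture for the actual ground states of a type I superconductor, with no symmetry assumption.

\begin{cor}
Let $0<\lambda<1$. Then $\tau>0$, and $\min_{\mathcal C_n}E$ has the expansion (\ref{eqThm3}). For every minimizer $(\psi,A)\in\mathcal C_n$ there is a point $x_0\in\R^2$ such that
\[
|\psi(x)|=U(|x-x_0|-R_n)+O(n^{-1/2}),\qquad B(x)=-V'(|x-x_0|-R_n)+O(n^{-1/2}),
\]
uniformly in $\R^2$, as $n\to\infty$. Moreover, the ground state energy is strictly concave in the degree for large $n$:
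\[
E_{n+1}-2E_n+E_{n-1}=-\pi\tau\lambda^{-1/4}n^{-3/2}+O(n^{-5/2}).
\]
\end{cor}
\begin{proof}
The integrand in (\ref{eqTau}) equals
\[
(1-\sqrt\lambda)\left(U'^2+U^2V^2\right)+\sqrt\lambda\,(U'-UV)^2+\left(V'+H_c(1-U^2)\right)^2+\sqrt\lambda\,(U^2V)'.
\]
The last term has integral zero, so $\tau>0$. The other assertions follow from Theorems \ref{thmWall} and \ref{thmMin}, the last one by taking $K=4$ in (\ref{eqThm3}).
\end{proof}

In particular, the surface energy of a large ground state is given by the one-dimensional wall. It cannot be lowered by placing zeros of $\psi$ along the interface or by any other two-dimensional pattern.

\end{document}
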